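\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\LCP}{\mathrm{LCP}}
\newcommand{\one}{\mathbf{1}}

\title{A polynomial shadow simplex method\\ for linear and convex quadratic programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dadush and H\"ahnle showed that the shadow simplex method with a randomly
perturbed objective is efficient on curved polyhedra. For an integer constraint
matrix with subdeterminants at most $\Delta$, their pivot count is polynomial in
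the dimension and in $\Delta$. We show that curvature is not needed if the bounds
on the variables are perturbed along with the objective, and that this extends to
convex quadratic programming.

We give a randomized algorithm that solves every feasible monotone linear
complementarity problem with integer data $(M,q)$ of order $n$ in an expected
$O(n^3\log(2n\Delta\|q\|_\infty))$ pivots. It works on the tableau of $M$ and
consists of one-parameter sweeps. For linear programs, these are runs of the primal
or dual shadow simplex method. After the rounding of Frank and Tardos, the count is
polynomial in $n$ and $\log\Delta$ alone. To our knowledge, this is the first
polynomial pivoting algorithm for convex quadratic programming.

The analysis rests on an intersection bound for complementary cones that does not
depend on the matrix. The intermediate bases are feasible for perturbed data only,
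so we obtain no bound on the diameter of polyhedra.
\end{abstract}

\section{Introduction}

The \emph{shadow simplex method} solves a linear program (LP) by moving the
objective along a segment and pivoting whenever the current basis stops being
optimal. Its dual version moves the right-hand side instead. The same idea, known
as \emph{parametric pivoting}, underlies Dantzig's self-dual method~\cite{Dan63} and
the methods of Wolfe~\cite{Wol59} and Lemke~\cite{Lem65} for convex quadratic
programming (QP). A single segment may require exponentially many
pivots~\cite{Mur80,Fat79}. An algorithm is free to choose its segments, however.

\begin{question}\label{q:main}
Can every LP and every convex QP be solved by polynomially many parametric pivots
on its own tableau, along segments that are chosen from the basic solutions seen so far?
\end{question}

If only the objective moves, the pivots follow edges of the feasible polyhedron,
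and one has to contend with its diameter. The published upper bounds are
quasi-polynomial~\cite{KK92,LGY26}, and OpenAI has recently reported polytopes whose
diameter is superpolynomial in the number of facets (see~\cite{CW26}).

Polynomial bounds are known when the constraint matrix is well conditioned. This
line of work runs from Dyer and Frieze~\cite{DF94}, through
\cite{BSEHN14,BR13,EV14}, to Dadush and H\"ahnle~\cite{DH14}. In dimension $n$,
they optimize with an expected $O(\frac{n^3}{\delta}\ln\frac n\delta)$ shadow
pivots, where $\delta$ measures the curvature of the polyhedron. For integer
matrices one has $\delta\ge 1/(n\Delta^2)$. Since $\Delta$ can be exponential even
for $0/1$ matrices, this does not give a polynomial bound for general LPs.

For general LPs, Kelner and Spielman~\cite{KS06} obtained a polynomial algorithm
by reducing the LP to deciding the boundedness of an auxiliary polyhedron. They run
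the shadow simplex method on that polyhedron with a random right-hand side, and
rescale when the run is too long. Bach, Black, Huiberts and Kafer~\cite{BBHK25}
analyze the method with perturbed bounds on the given LP. Their bound is polynomial
in the inverse of the feasibility tolerance.

Convex QP is solvable in polynomial time by the ellipsoid and interior point
methods~\cite{KTK79,KMY89}. For pivoting methods there are subexponential
bounds~\cite{Gar95}, and polynomial bounds for special classes of
matrices~\cite{CPS92}. We know of no polynomial bound for the general case.

\section{Results}\label{sec:results}

We answer Question~\ref{q:main} in the affirmative. We treat LP and convex QP
together through their optimality conditions.

\begin{definition}[Monotone LCP]
A matrix $M\in\R^{n\times n}$, not necessarily symmetric, is \emph{monotone} if
$\pr{x}{Mx}\ge0$ for all $x$. The problem $\LCP(M,q)$ is to find $x,s\in\R^n$ with
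\[
 s=Mx+q,\qquad x,s\ge0,\qquad \pr xs=0 .
\]
We call $q$ \emph{feasible} if the first two conditions can be satisfied.
\end{definition}

A \emph{basis} is a set $B\subseteq[n]$ for which the principal submatrix $M_{BB}$
is nonsingular; the empty set is a basis. In the pair $(x_j,s_j)$, the \emph{basic}
variable $y_j^+$ is $x_j$ if $j\in B$ and $s_j$ otherwise. The other variable
$y_j^-$ is \emph{nonbasic}. Solving for the basic variables gives the \emph{tableau}
\[
 y^+=z^B(q)+T^By^-,
\]
where $z^B$ is linear in $q$. We say that $B$ \emph{solves} $q$ if $z^B(q)\ge0$, and
that it \emph{strictly} solves $q$ if $z^B(q)>0$. A \emph{pivot} passes from $B$ to a
basis $B\triangle J$ with $|J|\le2$.

\begin{definition}[Condition number]
Let $\chi(M,q)$ be the least $\chi\ge1$ such that, for every basis $B$, all entries
of $T^B$ have absolute value at most $\chi$, and all nonzero entries of $z^B(q)$ have
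absolute value in $[1/\chi,\chi]$.
\end{definition}

\begin{definition}[Shifts and sweeps]
For $\omega=(p,r)\in\R^{2n}$, put $q[\omega]=q+r-Mp$. We call $p_j$ the \emph{shift}
of $x_j$, and $r_j$ the shift of $s_j$. A \emph{sweep} moves one coordinate of
$\omega$ and uses parametric pivots to maintain a basis that solves $q[\omega]$.
\end{definition}

The equation $s=Mx+q[\omega]$ says that $s-r=M(x-p)+q$. Shifting therefore amounts to
replacing the bounds $x,s\ge0$ of the original problem by $x\ge-p$ and $s\ge-r$.

\begin{theorem}[Optimization, see Section~\ref{sec:opt}]\label{thm:main}
Let $M$ be monotone, let $q$ be feasible, and let $\chi\ge\chi(M,q)$ be given.
Starting from the empty basis, Algorithm~1 finds a basis that solves $q$ by a
sequence of sweeps. It uses an expected $O(n^3\log(2n\chi))$ pivots, and a pivot
takes $O(n^2)$ arithmetic operations.
\end{theorem}

As in~\cite{DH14}, we work with real arithmetic and continuous random variables.
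For integer data, $\log\chi$ is at most polynomial in the encoding length.

\begin{corollary}[Integer data, see Section~\ref{sec:feas}]\label{cor:int}
Let $M\in\Z^{n\times n}$ be monotone, with subdeterminants bounded in absolute value by $\Delta\ge1$.
\begin{enumerate}
\item For nonzero $q\in\Z^n$, one can solve $\LCP(M,q)$, or decide that it is
infeasible, with an expected $O(n^3\log(2n\Delta\|q\|_\infty))$ pivots.
\item For any rational $q$, an expected $O(n^6+n^5\log\Delta)$ pivots suffice after
a polynomial-time rounding of $q$.
\end{enumerate}
\end{corollary}

\begin{corollary}[LP and QP, see Section~\ref{sec:lpqp}]\label{cor:lp}
Every convex QP with integer data can be solved with an expected number of pivots
polynomial in its encoding length. The LP
$\max\{\pr cx: Ax\le b,\ x\ge0\}$, with integer data and $A\in\Z^{m\times d}$, can be solved with an expected
\[
 O\big((m+d)^3\log((m+d)\Delta(1+\|b\|_\infty+\|c\|_\infty))\big)
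\]
pivots, where $\Delta\ge1$ bounds the subdeterminants of $A$. If the LP has an
optimum, it is found by primal and dual shadow simplex pivots on the tableau of $A$.
After rounding $b$ and $c$, the count is polynomial in $m$, $d$ and $\log\Delta$.
\end{corollary}

Compared with~\cite{DH14}, the dependence on $\Delta$ drops from polynomial to
logarithmic. In exchange, the right-hand side is perturbed, and the bound depends on
the number of constraints.

\paragraph{The method.}
Consider a sweep, with the other $2n-1$ shifts held fixed. The values of the moving
shift at which a basis $B$ strictly solves $q[\omega]$ form an open interval. If this
interval is nonempty and bounded below, we call its lower end a \emph{breakpoint}. The
values of the variables at the breakpoint are taken from the basic solution of $B$.
The pivots of a sweep occur at distinct breakpoints.

Call positive vectors $u,v\in\R^n$ \emph{balanced} if $u_kv_k$ is the same for all
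$k$. Our main tool is the following bound, in which the matrix does not appear.

\begin{theorem}[Intersection bound, see Section~\ref{sec:int}]\label{thm:int}
Let $M$ be monotone, $q\in\R^n$, $\ell,R>0$, and let $u,v$ be balanced. Let $r_j$
range over an interval $\Lambda$ of length $\ell v_j$. Let the other shifts be
independent, with each $p_k$ uniform on an interval of length $u_k$ and each $r_k$
uniform on an interval of length $v_k$. Then the expected number of breakpoints in
$\Lambda$ at which $x_j\le Ru_j$ is at most
\[
 1+4(n-1)\sqrt{\ell(R+1)} .
\]
The same bound holds if $p_j$ ranges over an interval of length $\ell u_j$ and we
count the breakpoints at which $s_j\le Rv_j$.
\end{theorem}

The idea is that a typical basis is well conditioned, although individual bases may
be arbitrarily bad. A large entry of the tableau forces a large principal minor of
order one or two. Pivoting on this minor leads to a basis that is optimal on a
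correspondingly larger set of shifts. These sets are disjoint, so large entries must
be rare.

The bound is useful only when the noise is within a polynomial factor of the values
of the variables. The algorithm therefore keeps balanced upper bounds $x^*\le U$ and
$s^*\le V$ on an unknown solution, and uses noise of size about $U/n$ and $V/n$. One
sweep of $r_j$ shows that $U_j$ or $V_j$ can be halved. After $n$ such sweeps the
bounds are balanced again, and after $O(\log(2n\chi))$ rounds the current basis
solves $q$.

\paragraph{Limitations.}
The intermediate bases solve shifted problems. For an LP they need not be vertices
of the given polyhedron, and the true objective need not improve monotonically. We
do not settle whether the diameter of a polyhedron is polynomial in $m$, $d$ and
$\log\Delta$. Once infeasible bases are allowed, short pivot sequences are known to
exist, and for LP they can be built from an optimal solution~\cite{FT99}. The content
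of Theorem~\ref{thm:main} is that the pivots themselves find such a sequence. We
claim no improvement in running time over other methods. In particular, strongly
polynomial algorithms for LP have recently been announced~\cite{SP26}.

\paragraph{Related work.}
Counting the crossings of a randomly translated segment by packing disjoint cones is
the approach of~\cite{DH14}. There the cones are assumed to be wide, and here a
comparison of determinants replaces that assumption. Comparing a basis with its
neighbors under a change of the data recalls the sign-invariant
model~\cite{AM85} and the isolation lemma~\cite{MVV87}. For LP, square-root
dependence on the inverse noise level appears in~\cite{BH25,BBHK25}. Adapting the
noise by rescaling is due to Kelner and Spielman~\cite{KS06}, and repeatedly halving
upper bounds on a solution is the strategy of Chubanov~\cite{Chu15}.

\paragraph{Organization.}
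Section~\ref{sec:prelim} collects the facts about tableaus that we use.
Section~\ref{sec:opt} presents and analyzes the algorithm, and Section~\ref{sec:int}
proves the intersection bound. Section~\ref{sec:pivot} describes the pivots of a
sweep. Sections~\ref{sec:feas} and~\ref{sec:lpqp} prove the corollaries. Two routine
proofs are in Appendix~\ref{sec:app}.

\section{Notation and definitions}\label{sec:prelim}

The matrix $M$ is monotone throughout. We use the classical theorem that a feasible
monotone LCP has a solution~\cite[Section~3.1]{CPS92}.

For a fixed basis $B$, let $\beta_j$ be the shift of the basic variable $y_j^+$, and
let $\nu_j$ be the shift of the nonbasic variable $y_j^-$. Writing the tableau for the
point $(x-p,s-r)$ gives
\begin{equation}\label{eq:shift}
 z^B(q[\omega])=z^B(q)+\beta-T^B\nu .
\end{equation}

A vector is \emph{generic} if it is not in the span of any $n-1$ columns of
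$[\,I\ \ {-M}\,]$. A segment is \emph{generic} if its endpoints are generic and it
avoids the span of any $n-2$ columns. A segment with a prescribed direction is almost
surely generic if each of its endpoints has a density.

\begin{lemma}\label{lem:tab}
Let $B$ be a basis and $T=T^B$.
\begin{enumerate}
\item $T$ is monotone, and $B\triangle J$ is a basis if and only if $\det T_{JJ}\ne0$.
\item For $J=\{i,j\}$ with $i\neq j$, we have $T_{ii}\ge0$, $\det T_{JJ}\ge0$ and
\[
 |T_{ij}|\le\sqrt{T_{ii}T_{jj}}+\sqrt{\det T_{JJ}} .
\]
If $T_{ii}=0$, then $T_{ij}=-T_{ji}$.
\item Any two solutions of $\LCP(M,q)$ satisfy $\pr x{s'}=\pr{x'}s=0$. If one basis
strictly solves $q$, then no other basis does.
\item If $q$ is feasible and generic, then some basis strictly solves it.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix~\ref{sec:app}.
\end{proof}

\paragraph{Scaling.}
Let $u,v$ be balanced, with $u_kv_k=\mu$. Divide $x_k$ and $p_k$ by $u_k$, and divide
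$s_k$, $r_k$ and $q_k$ by $v_k$. This replaces $M$ by
$\mu^{-1}\operatorname{diag}(u)M\operatorname{diag}(u)$, which is again monotone. The
bases and the signs of all variables are unchanged. In proofs we may therefore take
$u=v=\one$.

\section{Optimization}\label{sec:opt}

The algorithm uses the following routine.

\begin{lemma}[Parametric pivots, see Section~\ref{sec:pivot}]\label{lem:pivot}
Let a generic segment of vectors $q$ be given, together with a basis that solves its
first endpoint. One can follow the segment while maintaining a solving basis, with
one pivot at each change of basis. The process either reaches the other endpoint, or
stops at a point where the LCP has an unbounded ray of solutions. In the second case,
the rest of the segment is infeasible.
\end{lemma}

Put $\eps=1/(48n)$ and $\rho=1/(4n\chi^2)$. For positive vectors $U,V$, define the box
\[
 \Pi(U,V)=\{(p,r):\ \eps U\le p\le2\eps U,\ \ \eps V\le r\le2\eps V\}.
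\]
All random choices below are uniform and independent.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1: Optimization}
\begin{enumerate}
\item Draw $\omega^0\in[0,\rho]^{2n}$ and put $\tilde q=q[\omega^0]$. All sweeps refer to $\tilde q[\omega]$.
\item Set $U=2\chi\one$, $V=144n\chi^2\one$ and $B=\emptyset$. Draw $\omega\in\Pi(U,V)$.
\item While $B$ does not solve $q$, perform the following \emph{round}.
\begin{enumerate}
\item Set $(U',V')=(U,V)$. For $j=1,\dots,n$, \emph{probe} $j$ as follows. Sweep $r_j$
downward by $V_j/4$, inspecting $x_j$ just before each pivot and at the end.
\begin{itemize}
\item If $x_j\ge U_j/4$ at an inspection, or if a ray is met, stop the sweep and set $V_j'=V_j/2$.
\item Otherwise set $U_j'=U_j/2$.
\end{itemize}
Then undo the pivots of this sweep and restore $r_j$.
\item Draw $\omega'\in\Pi(U,V)$ and $\omega''\in\Pi(U',V')$. Move from $\omega$ to
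$\omega'$, and then to $\omega''$, sweeping one coordinate at a time.
\item Set $(U,V,\omega)=(U',V',\omega'')$.
\end{enumerate}
\item Return $B$.
\end{enumerate}
\end{minipage}}
\end{center}

Step~1 removes degeneracy. The point $\omega'$ in Step~3(b) is needed because $U'$ and
$V'$ depend on $\omega$. We must discard the old noise before we use them.

\begin{lemma}\label{lem:target}
Almost surely, some basis $B^*$ strictly solves $\tilde q$. This basis also solves
$q$. The entries of $\tilde q$ and of $z^{B^*}(\tilde q)$ are at most $2\chi$ in absolute value.
The least entry $\gamma$ of $z^{B^*}(\tilde q)$ satisfies $\Pr[\gamma\le g]\le2ng/\rho$ for all $g>0$.
\end{lemma}
\begin{proof}
See Appendix~\ref{sec:app}.
\end{proof}

Let $(x^*,s^*)$ be the basic solution of $B^*$ for $\tilde q$. The next lemma says what
a shifted solution reveals about it.

\begin{lemma}\label{lem:cut}
Let $U,V$ be balanced, with $x^*\le U$ and $s^*\le V$. Suppose that
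$\eps U/2\le p\le2\eps U$ and $\eps V/2\le r\le2\eps V$. Fix $j$. For $0\le\tau\le1/4$,
let $\omega^\tau$ be obtained from $(p,r)$ by decreasing $r_j$ by $\tau V_j$. Let
$(x,s)$ solve $\LCP(M,\tilde q[\omega^\tau])$.
\begin{enumerate}
\item If $\tau=0$, then $x\le6nU$ and $s\le6nV$.
\item If $x_j\ge U_j/4$, then $s_j^*\le V_j/2$.
\item If $\tau=1/4$ and $x_j<U_j/4$, then $x_j^*\le U_j/2$.
\item On any unbounded ray of solutions, $x_j$ is unbounded.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale so that $U=V=\one$, and write $r^\tau=r-\tau e_j$. Both $(x-p,s-r^\tau)$ and
$(x^*,s^*)$ satisfy the equation $s=Mx+\tilde q$. Monotonicity gives
$\pr{x-p-x^*}{s-r^\tau-s^*}\ge0$. Since $\pr xs=0$, this becomes
\[
 \pr x{s^*+r^\tau}+\pr s{x^*+p}\le\pr{x^*+p}{s^*+r^\tau}.
\]
We have $\pr{x^*}{s^*}=0$, and hence $x_k^*+s_k^*\le1$ for all $k$. The right-hand side is
therefore at most $2n\eps+4n\eps^2-\tau x_j^*\le 3n\eps-\tau x_j^*$. It follows that
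\begin{equation}\label{eq:cut}
 \frac\eps2\sum_{k}(x_k+s_k)+x_j(s_j^*-\tau)+\tau x_j^*\le3n\eps=\frac1{16}.
\end{equation}
Setting $\tau=0$ gives the first claim. If $x_j\ge1/4$, then $s_j^*-\tau\le1/4$, which
gives the second. If $\tau=1/4$, then $x_j^*\le x_j+1/4$, which gives the third.
Finally, a bound on $x_j$ bounds all the variables by~\eqref{eq:cut}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition on $\omega^0$, and hence on $B^*$ and $\gamma$. For the analysis, let the loop
continue even after a basis solving $q$ has been found. Then, at the start of each
round, $\omega$ is uniform on $\Pi(U,V)$ conditionally on the current $U$ and $V$. Every
sweep has one of $2n$ fixed directions, and both endpoints of its full segment have a
density. So almost surely all sweeps are generic.

\emph{Correctness of the rounds.}
Initially, each entry of $\tilde q+r-Mp$ is at least
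$-2\chi+3\chi^2-4n\eps\chi^2>0$. The empty basis therefore solves $\tilde q[\omega]$.
Moreover $x^*\le U$ and $s^*\le V$ by Lemma~\ref{lem:target}.

Parts 2--4 of Lemma~\ref{lem:cut} show that every probe preserves these two
inequalities. A round halves exactly one of $U_j$ and $V_j$ for each $j$. After $t$
rounds, $U$ and $V$ are thus balanced, with common product
\[
 \mu_t=288\,n\chi^3\,2^{-t}.
\]
In Step~3(b) all shifts are nonnegative, so $(x^*+p,s^*+r)$ is a feasible point for
$\tilde q[\omega]$. By Lemma~\ref{lem:pivot}, the sweeps of this step reach their endpoints.

\emph{The number of rounds.}
In each pair, the variable that is basic for $B^*$ has value at least $\gamma$ in
$(x^*,s^*)$, so its upper bound is at least $\gamma$. After $t$ rounds, the upper bound
of its partner is then at most $\mu_t/\gamma$, and the shift of the partner is at most
$2\eps\mu_t/\gamma$. By~\eqref{eq:shift}, every entry of $z^{B^*}(\tilde q[\omega])$ is at least
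\[
 \gamma-n\chi\cdot\frac{2\eps\mu_t}{\gamma}=\gamma-\frac{\chi\mu_t}{24\gamma}.
\]
This is positive once $2^t>12n\chi^4/\gamma^2$. At that point the current basis is $B^*$,
by Lemma~\ref{lem:tab}(3), and it solves $q$. The actual algorithm therefore performs at most
\[
 t_0=1+\max\{0,\lceil\log_2(12n\chi^4/\gamma^2)\rceil\}
\]
rounds. The number $t_0$ depends only on $\omega^0$, and the tail bound of
Lemma~\ref{lem:target} gives $\E[t_0]=O(\log(2n\chi))$.

\emph{The cost of a probe.}
Condition on $U$ and $V$, and apply Theorem~\ref{thm:int} with $u=\eps U$ and $v=\eps V$.
The shift $r_j$ stays in $[\eps V_j-V_j/4,\,2\eps V_j]$, so we may take $\ell=12n+1$. The sweep
moves downward, and it pivots only at breakpoints where $x_j<U_j/4$. So we may take
$R=12n$. The expected number of pivots is at most $1+4(n-1)(12n+1)\le48n^2$. Undoing
them doubles this number.

\emph{The cost of Step 3(b).}
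For the move from $\omega$ to $\omega'$, condition on $U$ and $V$ only. For the move from
$\omega'$ to $\omega''$, condition on $U'$ and $V'$ as well. In both cases, the endpoints of the
move are independent and uniform on their boxes. During any one sweep, the other
$2n-1$ shifts are therefore independent and uniform on intervals.

Take $u=\eps U/2$ and $v=\eps V/2$. In these units, each of the intervals has length
$1$ or $2$. If the length is $2$, we also condition on the half that contains the
shift. The moving shift stays in a fixed interval of length $\ell=3$. By
Lemma~\ref{lem:cut}(1), every breakpoint passed meets the condition of
Theorem~\ref{thm:int} with $R=12n/\eps=576n^2$. Each of the $4n$ sweeps thus takes at most
\[
 1+4(n-1)\sqrt{3(576n^2+1)}\le168n^2
\]
pivots in expectation.

Conditionally on $\omega^0$, each round takes at most $96n^3+672n^3=768n^3$ pivots in
expectation. Summing over the first $t_0$ rounds and averaging over $\omega^0$ gives the
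bound. A pivot updates the tableau in $O(n^2)$ operations. The remaining work is
$O(n^2)$ per sweep, and there are $5n$ sweeps per round.
\end{proof}

\section{Intersection bounds}\label{sec:int}

In this section we prove Theorem~\ref{thm:int}. Scale so that $u=v=\one$. The argument
is the same whether $p_j$ or $r_j$ moves, and we write $\Lambda$ for the range of the moving
shift. Every other shift is uniform on an interval of length $1$.

Call a basis \emph{active} if the moving shift belongs to one of its nonbasic variables,
that is, if the moving shift is $\nu_j$. For an active basis, the variable that the
theorem requires to be at most $R$ is the basic variable $y_j^+$.

Fix $i\ne j$. The active bases fall into two classes, according to whether they contain
$i$. Let $\mathcal B$ be one of these classes. The symbols $\beta_i,\nu_i,\beta_j,\nu_j$ then denote
the same four shifts for all $B\in\mathcal B$. Let $[a_i,a_i+1]$ and $[a_j,a_j+1]$ be the ranges of
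$\beta_i$ and $\beta_j$, and put
\[
 I_i=[a_i,\,a_i+1],\qquad I_j=[a_j-R,\,a_j+1].
\]
For $B\in\mathcal B$, write $b(\nu)=z^B(q)-T^B\nu$. By~\eqref{eq:shift}, the basic values are
$b(\nu)+\beta$. Let $D_B\subseteq\R^{2n-2}$ be the set of points
$(\nu,(\beta_k)_{k\ne i,j})$, with each coordinate in its range, such that
\[
 -b_i(\nu)\in I_i,\qquad -b_j(\nu)\in I_j,\qquad b_k(\nu)+\beta_k>0\quad(k\ne i,j).
\]
Let $\varphi_B$ be the volume of $D_B$.

\begin{lemma}\label{lem:wall}
Let $B\in\mathcal B$. The probability that, for some $\nu_j\in\Lambda$, the basic solution of $B$ is
nonnegative and has $y_i^+=0$ and $y_j^+\le R$ is at most $|T^B_{ij}|\,\varphi_B$.
\end{lemma}
\begin{proof}
For such a $\nu_j$, we have $\beta_i=-b_i(\nu)$ and
$-b_j(\nu)\in[\beta_j-R,\beta_j]\subseteq I_j$. The point $(\nu,(\beta_k)_{k\ne i,j})$ therefore lies
in the set defined like $D_B$ but with weak inequalities. This set also has volume $\varphi_B$.

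Hence the vector of all random shifts other than $\beta_j$ lies in the image of this set
under the affine map that replaces $\nu_j$ by $-b_i(\nu)$. That map has Jacobian
$|T^B_{ij}|$, and the vector is uniform on a unit cube.
\end{proof}

The next lemma is the core of the proof. The determinant of the empty matrix is $1$.

\begin{lemma}\label{lem:exchange}
For every $J\subseteq\{i,j\}$,
\[
 \sum_{B\in\mathcal B}\varphi_B\det T^B_{JJ}\le
 \begin{cases}\ell&\text{if }j\notin J,\\ R+1&\text{if }j\in J.\end{cases}
\]
\end{lemma}
\begin{proof}
Define a box $\Sigma$ of dimension $2n-2$ in the space of shifts as follows.
\begin{itemize}
\item For $k\notin\{i,j\}$, both shifts of pair $k$ vary over their ranges.
\item For $k\in\{i,j\}\setminus J$, the shift $\nu_k$ varies over its range, and $\beta_k$ is fixed at $a_k+2$.
\item For $k\in J$, the shift $\beta_k$ varies over $I_k$, and $\nu_k$ is fixed at a number $\bar\nu_k$
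that is larger than every point of its range.
\end{itemize}
This box is the same for all $B\in\mathcal B$. Its volume is $\ell$ if $j\notin J$, and $R+1$ if $j\in J$.

Let $B\in\mathcal B$ have $\det T^B_{JJ}>0$, so that $B'=B\triangle J$ is a basis. Map $D_B$ into
$\Sigma$ by replacing the coordinates $\nu_J$ with $\beta_J=-b_J(\nu)$ and keeping the other
coordinates. This map is affine, with Jacobian $\det T^B_{JJ}$. Its image therefore has volume
$\varphi_B\det T^B_{JJ}$.

We claim that $B'$ strictly solves $q[\omega]$ for every $\omega$ in the image. Take the point of $D_B$
that is mapped to $\omega$, and let $\nu$ be its first block of coordinates. The point with
$y^-=-\nu$ and $y^+=b(\nu)$, written in the tableau of $B$, satisfies $s=Mx+q$. At this point,
every variable that is nonbasic for $B'$ equals the negative of its shift in $\omega$. Adding the
shifts $\omega$ to the point therefore gives the basic solution of $B'$ for $q[\omega]$. Its basic
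values are
\[
 \bar\nu_k-\nu_k\quad(k\in J),\qquad
 b_k(\nu)+a_k+2\quad(k\in\{i,j\}\setminus J),\qquad
 b_k(\nu)+\beta_k\quad(k\notin\{i,j\}).
\]
All of these are positive, which proves the claim.

Distinct bases $B$ give distinct bases $B'$. By Lemma~\ref{lem:tab}(3), the images are
pairwise disjoint subsets of $\Sigma$. Adding their volumes proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Suppose first that $B$ is not active, so that the moving shift is $\beta_j$. By~\eqref{eq:shift},
the values at which $B$ strictly solves $q[\omega]$ form either the empty set or an interval
that is unbounded above. Two such unbounded intervals would overlap. The inactive bases
thus contribute at most one breakpoint in total.

Now suppose that $B$ is active. At its breakpoint, the basic solution is nonnegative, and
some basic value that strictly increases with $\nu_j$ is zero. The value $y_j^+$ has slope
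$-T^B_{jj}\le0$, so the vanishing value is $y_i^+$ for some $i\ne j$.

Fix $i$ and one of the two classes $\mathcal B$, and write $J=\{i,j\}$. By Lemma~\ref{lem:wall}, the
expected number of these breakpoints with $y_j^+\le R$ is at most
$\sum_{B\in\mathcal B}\varphi_B|T^B_{ij}|$. Lemma~\ref{lem:tab}(2), the Cauchy--Schwarz inequality and
Lemma~\ref{lem:exchange} give
\begin{align*}
 \sum_{B}\varphi_B|T^B_{ij}|
 &\le\Big(\sum_B\varphi_BT^B_{ii}\Big)^{1/2}\Big(\sum_B\varphi_BT^B_{jj}\Big)^{1/2}
 +\Big(\sum_B\varphi_B\Big)^{1/2}\Big(\sum_B\varphi_B\det T^B_{JJ}\Big)^{1/2}\\
 &\le2\sqrt{\ell(R+1)} .
\end{align*}
There are $n-1$ choices of $i$ and two classes for each, which proves the theorem.
\end{proof}

\section{The pivots of a sweep}\label{sec:pivot}

The procedure is classical parametric principal pivoting~\cite{CPS92}. We describe it
so that the paper is self-contained.

\begin{proof}[Proof of Lemma~\ref{lem:pivot}]
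Let $B$ be the current basis, with tableau matrix $T$. Its basic values $z$ are affine
functions along the segment. Advance until one of them, say $z_i$, reaches zero. As the
segment is generic, the other values are positive at this point, and the point is not an
endpoint. There are three cases.

If $T_{ii}>0$, pivot to $B\triangle\{i\}$. The new basic variable of pair $i$ has value
$-z_i/T_{ii}$, which is positive just past the current point. The other basic values do not
change at the current point.

Suppose that $T_{ii}=0$ and $T_{ki}\ge0$ for all $k$. Increasing $y_i^-$ from zero keeps
$y_i^+=0$ and keeps all variables nonnegative. This gives a ray of solutions. By
Lemma~\ref{lem:tab}(2), we have $T_{ik}\le0$ for all $k$. Past the current point $z_i<0$, so
row $i$ of the tableau proves infeasibility.

Suppose finally that $T_{ii}=0$ and some $T_{ki}$ is negative. Increase $y_i^-$ until a basic
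variable $y_k^+$ reaches zero. The index $k$ is unique, because a tie would give a solution
with at most $n-2$ nonzero variables. We have $T_{ik}=-T_{ki}>0$, so the principal minor on
$\{i,k\}$ is positive. Pivot to $B\triangle\{i,k\}$. At the current point, the only new basic value
that vanishes is that of pair $k$. By row $i$ of the old tableau, this value equals
$-z_i/T_{ik}$, which is positive just past the current point.

After either kind of pivot, the new basis strictly solves an interval of the segment that
starts at the current point. No basis is visited twice, so the process terminates.
\end{proof}

\section{Feasibility}\label{sec:feas}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
The columns of $[\,I\ \ {-M}\,]$ that belong to the basic variables form an integer matrix. Its
determinant and its cofactors are at most $\Delta$ in absolute value. By Cramer's rule, the
entries of every $T^B$ are at most $\Delta$ in absolute value, and
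\begin{equation}\label{eq:cramer}
 z^B_i(q)=\pr gq/h\qquad\text{for some } g\in\Z^n,\ h\in\Z
 \text{ with }\|g\|_\infty\le\Delta,\ 1\le h\le\Delta,
\end{equation}
where $g$ and $h$ do not depend on $q$. For nonzero integer $q$, we may therefore take
$\chi=n\Delta\|q\|_\infty$. This proves the first part for feasible $q$.

To decide feasibility, use the standard bordered problem
\[
 M'=\begin{pmatrix}M&\one\\-\one^{\mathsf T}&0\end{pmatrix},\qquad
 q'=\begin{pmatrix}q\\ n\chi+1\end{pmatrix},
\]
and call its additional pair $(x_0,s_0)$. The matrix $M'$ is monotone, and its subdeterminants
are at most $n^2\Delta$ in absolute value. The choice $x=0$, $x_0=\|q\|_\infty$ shows that $q'$ is
feasible. So Theorem~\ref{thm:main} solves this problem within the claimed bound.

If the solution found has $x_0=0$, then $q$ is feasible. Conversely, if $q$ is feasible, then some
basis solves it by Lemma~\ref{lem:target}. The basic solution has $\pr\one x\le n\chi$, so it extends
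to a solution of the bordered problem with $s_0>0$. By Lemma~\ref{lem:tab}(3), every solution
then has $x_0=0$. Once we know that $q$ is feasible, we run Algorithm~1 on $(M,q)$.

For the second part we use the following theorem of Frank and Tardos~\cite{FT87}. Given a
rational $q\in\R^n$ and a positive integer $N$, one can compute in polynomial time a vector
$\bar q\in\Z^n$ with $\|\bar q\|_\infty\le2^{4n^3}N^{n(n+2)}$, such that $\pr g{\bar q}$ and $\pr gq$ have the
same sign for all $g\in\Z^n$ with $\|g\|_1\le N-1$.

Take $N=n\Delta+1$. By~\eqref{eq:cramer}, the vectors $q$ and $\bar q$ are solved by the same bases.
In particular, one is feasible if and only if the other is. If $\bar q=0$, the empty basis solves
both. Otherwise we apply the first part to $\bar q$, with
$\log\|\bar q\|_\infty=O(n^3+n^2\log\Delta)$.
\end{proof}

\section{Linear and quadratic programs}\label{sec:lpqp}

\begin{proof}[Proof of Corollary~\ref{cor:lp}]
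Consider the program
\[
 \min\{\tfrac12\pr x{Qx}-\pr cx:\ Ax\le b,\ x\ge0\},
\]
where $Q$ is symmetric and positive semidefinite. Free variables can be split in the usual
way. The Karush--Kuhn--Tucker conditions form the LCP of order $n=m+d$ with
\[
 M=\begin{pmatrix}Q&A^{\mathsf T}\\-A&0\end{pmatrix},\qquad q=\begin{pmatrix}-c\\ b\end{pmatrix}.
\]
The matrix $M$ is monotone, and the LCP has a solution exactly when the program has an
optimum. By Hadamard's inequality, the subdeterminants of $M$ have polynomial encoding
length. So Corollary~\ref{cor:int} applies.

Now let $Q=0$. Every nonzero subdeterminant of $M$ is, up to sign, a product of at most two
subdeterminants of $A$. It is therefore at most $\Delta^2$ in absolute value, and
Corollary~\ref{cor:int} gives the stated bounds.

The bases of $M$ correspond to the nonsingular square submatrices of $A$, that is, to the bases
of the LP. Since $\pr x{Mx}$ vanishes identically, every $T^B$ is skew-symmetric. Every pivot
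therefore has $|J|=2$ and is an ordinary exchange in the simplex tableau. A sweep moves $q$
along a unit vector or along a column of $M$, so it changes either $c$ alone or $b$ alone. In the
first case it is a run of the shadow simplex method, and in the second it is a run of the dual
version.
\end{proof}

If the only constraints of a convex QP are $x\ge0$, then a shift changes nothing but the
linear term of the objective. In this case, every point that Algorithm~1 visits is feasible
for the given program.

\appendix
\section{Additional proofs}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:tab}]
(1) For $q=0$ we have $\pr{y^-}{Ty^-}=\pr{y^-}{y^+}=\pr x{Mx}\ge0$, so $T$ is monotone. A set is a
basis exactly when its nonbasic variables parametrize the solutions of $s=Mx$. For
$B\triangle J$, this means that the map $y^-\mapsto(y_J^+,y^-_{[n]\setminus J})$ is invertible, which is
equivalent to $\det T_{JJ}\neq0$.

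(2) Write $T_{ij}=\sigma+\alpha$ and $T_{ji}=\sigma-\alpha$. The symmetric part of $T$ is positive
semidefinite, so $T_{ii},T_{jj}\ge0$ and $\sigma^2\le T_{ii}T_{jj}$. It follows that
$\det T_{JJ}=T_{ii}T_{jj}-\sigma^2+\alpha^2\ge\alpha^2$. All the claims follow from these inequalities.

(3) Monotonicity gives $0\le\pr{x-x'}{s-s'}=-\pr x{s'}-\pr{x'}s$, so both inner products vanish.
If $B$ and $B'$ both strictly solved $q$, then an index in $B\triangle B'$ would make one of them
positive.

(4) A solution exists. It expresses $q$ as a nonnegative combination of columns of
$[\,I\ \ {-M}\,]$, using at most one column from each pair. As $q$ is generic, exactly $n$
coefficients are positive and the corresponding columns are independent. These columns
define the required basis.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:target}]
The vector $\tilde q$ is feasible because $\omega^0\ge0$, and it is almost surely generic. So $B^*$
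exists by Lemma~\ref{lem:tab}(4). By~\eqref{eq:shift}, every basis $B$ satisfies
\[
 \|z^B(\tilde q)-z^B(q)\|_\infty\le\rho(1+n\chi)\le\frac1{2\chi}.
\]
Taking $B=\emptyset$ and $B=B^*$ gives the two bounds of $2\chi$. The same estimate shows that all
entries of $z^{B^*}(q)$ exceed $-1/\chi$. By the definition of $\chi$, they are then nonnegative.

For the tail bound, choose one of the $2n$ variables and fix all shifts except its own. Consider
a basis in which this variable is basic. If the basis strictly solves the problem for some value
of the shift, then it does so for all larger values. By Lemma~\ref{lem:tab}(3), there is at most
one such basis. In that basis, the variable lies in $(0,g]$ only when its shift lies in an interval
of length $g$. This has probability at most $g/\rho$, and a union bound over the $2n$ variables
completes the proof.
\end{proof}

\end{document}
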